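\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bd}{\mathbf{d}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\coker}{coker}
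\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[The $u$-equations of an algebra]{The $u$-equations of a representation-finite algebra and the $g$-fan}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite-dimensional algebra with finitely many indecomposable modules determines a system of $u$-equations, which generalizes the Koba--Nielsen equations for the moduli space of points on a line. We prove that these equations always generate a prime ideal, and that they define a smooth rational variety whose boundary strata are indexed by presilting complexes. The same method shows that the $g$-fan of every $\tau$-tilting finite algebra arises from the fan of coordinate orthants by subdividing two-dimensional cones. In particular, its $\tau$-tilting complex carries a binary geometry and satisfies the conjectures of Gal and of Nevo and Petersen.
\end{abstract}

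\maketitle

\section{Introduction}

Let $\Lambda$ be a finite-dimensional algebra over an algebraically closed field $k$, with $n$ simple modules. Write $\cK$ for the homotopy category of complexes $P^{-1}\to P^0$ of finitely generated projective $\Lambda$-modules. The \emph{compatibility degree} of two such complexes is
\[
 c_\Lambda(x,y)=\dim\Hom(x,y[1])+\dim\Hom(y,x[1]).
\]
If $\Lambda$ is representation-finite, then the set $\ind\cK$ of isomorphism classes of indecomposable objects is finite. The \emph{$u$-equations} of $\Lambda$ are
\begin{equation}\label{eqn:uLambda}
 u_x+\prod_{y\in\ind\cK}u_y^{\,c_\Lambda(x,y)}=1\qquad(x\in\ind\cK).
\end{equation}

For a linearly oriented quiver of type $A_n$, these are the equations of Koba and Nielsen \cite{KN69}. They define Brown's partial compactification of the moduli space $M_{0,n+3}$ \cite{Bro09}. For Dynkin quivers they define the cluster configuration spaces of Arkani-Hamed, He, Lam and Thomas \cite{AHLT23}, which were shown to be smooth and irreducible in \cite{AHL21}.

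For an arbitrary representation-finite algebra, Arkani-Hamed, Frost, Plamondon, Salvatori and Thomas \cite{AFPST25} constructed an irreducible $n$-dimensional variety on which \eqref{eqn:uLambda} holds. Their variety is defined by another system of equations, built from $F$-polynomials. The system \eqref{eqn:uLambda} has as many equations as unknowns, so besides this variety it could well have further components, such as isolated points.

\subsection{Main results}

We settle the following question. To our knowledge it has remained open for general $\Lambda$.

\begin{question}\label{q:prime}
Do the $u$-equations of a representation-finite algebra generate a prime ideal? In other words, do they suffice to define its configuration space?
\end{question}

The answer has a geometric half and a representation-theoretic half. Any symmetric matrix $c$ of nonnegative integers has $u$-equations, and they define a scheme $U(c)$. In Section~\ref{sec:background} we introduce a move on such matrices that adds one row and one column. We call $c$ \emph{pentagonal of rank $n$} if these moves produce it from the matrix of the equations $u_{i^+}+u_{i^-}=1$, $1\le i\le n$. A set $S$ of indices is \emph{compatible} if $c$ vanishes on $S\times S$.

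\begin{theoremletter}[Theorem~\ref{thm:geometry}]\label{thm:A}
If $c$ is pentagonal of rank $n$, then its $u$-equations generate a prime ideal, and $U(c)$ is a smooth rational variety of dimension $n$. The subscheme on which $u_v=0$ for all $v\in S$ is smooth and irreducible of dimension $n-|S|$ if $S$ is compatible, and is empty otherwise.
\end{theoremletter}

\begin{theoremletter}[Theorem~\ref{thm:repfinite}]\label{thm:B}
If $\Lambda$ is representation-finite, then $c_\Lambda$ is pentagonal of rank $n$. In particular, the answer to Question~\ref{q:prime} is yes.
\end{theoremletter}

The argument also applies to the larger class of $\tau$-tilting finite algebras, which includes algebras of wild representation type.

\begin{theoremletter}[Theorem~\ref{thm:fan} and Corollary~\ref{cor:gamma}]\label{thm:C}
If $\Lambda$ is $\tau$-tilting finite, then its $g$-fan is obtained from the fan of coordinate orthants in $\RR^n$ by finitely many star subdivisions of two-dimensional cones. Consequently, its $\tau$-tilting complex carries a smooth binary geometry, and the $\gamma$-vector of this complex is the $f$-vector of a flag complex.
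\end{theoremletter}

\subsection{Summary of the proof}

For Theorem~\ref{thm:A}, suppose that a move turns $c$ into $c'$, and let $u_s$ be the new variable. Inverting $u_s$ identifies $U(c')$ with an open subset of $U(c)$. Irreducibility therefore passes from $U(c)$ to $U(c')$ as soon as $u_s$ is not a zero divisor. We check this in local coordinates, where $U(c')$ turns out to be an open subset of a blow-up of $U(c)$.

For Theorem~\ref{thm:B}, we bring the differential of a two-term complex into normal form one block at a time. This is the reduction algorithm of Kleiner and Roiter \cite{KR75} and Drozd \cite{Dro80}, which we use in the bimodule form of Crawley-Boevey \cite{CB90}. The algorithm is classical. Our addition is to follow the compatibility degree through it. A block that can be cleared changes nothing. A block that is a linear map between two different spaces contributes exactly one move. The only other possibility, an endomorphism up to conjugation, would give infinitely many indecomposables.

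For Theorem~\ref{thm:C}, we run the same algorithm but discard the branches that contain no presilting complex.

\begin{remark}
We define $U(c)$ over $\CC$. The proof of Theorem~\ref{thm:A} works without change over any algebraically closed field, whether or not it is related to $k$.
\end{remark}

\begin{remark}
We say nothing about the infinite systems of $u$-equations attached to representation-infinite algebras. The binary geometry in Theorem~\ref{thm:C} has one variable for each indecomposable presilting complex. Its exponents have the same zeros as $c_\Lambda$, but in general not the same values. Example~\ref{ex:dual} shows that the values must be allowed to change.
\end{remark}

\subsection{A remark on related constructions}

When $c$ has zero diagonal, the conclusion of Theorem~\ref{thm:A} says that $U(c)$ is a \emph{binary geometry} in the sense of \cite{AHLT23, Lam24}. Examples beyond the cluster complexes were studied by He, Li, Raman and Zhang \cite{HLRZ20} and by Bossinger, Telek and Tillmann-Morris \cite{BTT24}. Theorem~\ref{thm:A} and Lemma~\ref{lem:complex} supply one for every simplicial complex obtained from the boundary of a cross-polytope by edge subdivisions. These complexes are dual to the $2$-truncated cubes of Buchstaber and Volodin \cite{BV12}, among which are all flag nestohedra.

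Edge subdivisions of cluster complexes and subword complexes were studied by Gorsky \cite{Gor14}. For $n=2$, Theorem~\ref{thm:C} is contained in the classification of $g$-fans by Aoki, Higashitani, Iyama, Kase and Mizuno \cite{AHIKM23}. Finally, our move is a form of the five-term relation for the dilogarithm. The link between that relation and the quiver $A_2$ is well known; see for instance Reineke \cite{Rei10}.

\subsection{Structure of the paper}

Section~\ref{sec:background} fixes notation and defines the move. Theorem~\ref{thm:A} is proved in Section~\ref{sec:A}. Section~\ref{sec:matrix} recalls matrix problems, and Section~\ref{sec:step} analyzes one step of their reduction, with full proofs. Theorems~\ref{thm:B} and~\ref{thm:C} are proved in Sections~\ref{sec:B} and~\ref{sec:C}.

\section{Background: $u$-equations and two-term complexes}\label{sec:background}

\subsection{Exponent matrices}

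An \emph{exponent matrix} on a finite set $V$ is a symmetric function $c:V\times V\to\ZZ_{\ge0}$. Diagonal entries may be nonzero. We regard $V$ as the standard basis of $\ZZ^V$, and $c$ as a bilinear form. Put
\[
 R(c)=\CC[u_v: v\in V]\Big/\Big(u_v+\prod_{y\in V}u_y^{\,c(v,y)}-1:\ v\in V\Big),
\]
and $U(c)=\Spec R(c)$. For $S\subseteq V$, let $U(c)_S$ be the closed subscheme defined by $u_v=0$ for $v\in S$.

If $u_v$ vanishes at a point, then the $v$-th equation shows that $u_y$ does not vanish there whenever $c(v,y)>0$. So $U(c)_S$ is empty unless $S$ is compatible. The compatible sets form a simplicial complex $\Delta(c)$.

Let $V_0=\{1^+,1^-,\dots,n^+,n^-\}$. Let $c_0$ be the exponent matrix on $V_0$ with $c_0(i^+,i^-)=c_0(i^-,i^+)=1$ and all other entries zero. Then $\Delta(c_0)$ is the boundary of the $n$-dimensional cross-polytope.

\begin{definition}\label{def:move}
Let $c$ be an exponent matrix on $V$, and let $a,b\in V$ be distinct. Put $V'=V\sqcup\{s\}$. Let $\pi:\ZZ^{V'}\to\ZZ^V$ fix each element of $V$ and send $s$ to $a+b$. The \emph{pentagon move at $\{a,b\}$} replaces $c$ by the exponent matrix
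\[
 c'(x,y)=c(\pi x,\pi y)+x_ay_b+x_by_a\qquad(x,y\in\ZZ^{V'}).
\]
A matrix is \emph{pentagonal of rank $n$} if, up to relabeling, it is obtained from $c_0$ by finitely many pentagon moves.
\end{definition}

We do not require $\{a,b\}$ to be compatible.

\begin{lemma}\label{lem:complex}
If $\{a,b\}\in\Delta(c)$, then $\Delta(c')$ is the stellar subdivision of $\Delta(c)$ at this edge, and $c'(s,s)=0$. Otherwise $\Delta(c')=\Delta(c)$.
\end{lemma}

\begin{proof}
No set containing both $a$ and $b$ is compatible for $c'$. Let $S\subseteq V$ be any other set. Since all entries are nonnegative, $S\in\Delta(c')$ if and only if $S\in\Delta(c)$. Likewise $S\cup\{s\}\in\Delta(c')$ if and only if $S\cup\{a,b\}\in\Delta(c)$. Both assertions follow.
\end{proof}

\subsection{Two-term complexes}

Let $P_1,\dots,P_n$ be the indecomposable projective $\Lambda$-modules. A complex $P^{-1}\to P^0$ is \emph{minimal} if its differential lies in the radical $\rad(P^{-1},P^0)$. We recall some standard facts; see \cite[Section 3]{AIR14}. Every object of $\cK$ is isomorphic to a minimal complex, which is unique up to isomorphism of complexes. A minimal complex is indecomposable in $\cK$ exactly when it is indecomposable as a complex. The indecomposable objects are the $P_i[1]$ and the minimal projective presentations of the indecomposable modules.

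\begin{example}\label{ex:dual}
Let $\Lambda=k[t]/(t^2)$. The indecomposables are $\Lambda$, $\Lambda[1]$ and $\Lambda\xrightarrow{t}\Lambda$. Call their variables $u_+$, $u_-$ and $u_s$. The $u$-equations are
\[
 u_++u_-^2u_s=1,\qquad u_-+u_+^2u_s=1,\qquad u_s+u_+u_-u_s^2=1.
\]
This matrix arises from $c_0$ by one move, and the solutions form a curve. If we omit $u_s$ and keep the remaining exponents, only finitely many solutions are left.
\end{example}

\subsection{The $g$-fan}

An object $x\in\cK$ is \emph{presilting} if $c_\Lambda(x,x)=0$. Its \emph{$g$-vector} is $[P^0]-[P^{-1}]\in\ZZ^n$, written in the basis $[P_i]$. The \emph{$\tau$-tilting complex} $\Delta(\Lambda)$ has the indecomposable presilting objects as vertices, and a set of them is a face if its direct sum is presilting. The $g$-vectors of each face span a cone, and these cones form the \emph{$g$-fan}.

The algebra $\Lambda$ is \emph{$\tau$-tilting finite} if $\Delta(\Lambda)$ is finite. We need the following result only in Section~\ref{sec:C}. It combines the completeness of the $g$-fan \cite{DIJ19} with the fact that its maximal cones are spanned by bases of $\ZZ^n$ \cite[Theorem 5.1]{AIR14}.

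\begin{theorem}[\cite{AIR14, DIJ19}]\label{thm:complete}
If $\Lambda$ is $\tau$-tilting finite, then every element of $\ZZ^n$ is the $g$-vector of a presilting object of $\cK$.
\end{theorem}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

We prove a slightly stronger statement, which is better suited to induction. A \emph{corner} of $U(c)$ is a point all of whose coordinates lie in $\{0,1\}$.

\begin{theorem}\label{thm:geometry}
Let $c$ be pentagonal of rank $n$. For every $S\in\Delta(c)$, including $S=\emptyset$, the scheme $U(c)_S$ is smooth and irreducible of dimension $n-|S|$, and contains a corner. Moreover $U(c)$ is rational. In particular, $R(c)$ is a domain.
\end{theorem}

The theorem is clear for $c_0$, since $U(c_0)$ is an affine space with coordinates $u_{i^+}=1-u_{i^-}$. For the rest of the section we assume it for $c$, and let $c'$ be the result of the move at $\{a,b\}$. We write $U=U(c)$ and $U'=U(c')$. The coordinates of $U$ are denoted by $w_v$, and those of $U'$ by $u_v$.

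\begin{lemma}\label{lem:presentation}
The ring $R(c')$ is obtained from $R(c)$ by adjoining two variables $u_a,u_b$ subject to
\begin{equation}\label{eqn:two}
 u_a+(1-w_a)u_b=1,\qquad u_b+(1-w_b)u_a=1.
\end{equation}
Under this identification, $u_v=w_v$ for $v\in V\setminus\{a,b\}$, and
\begin{equation}\label{eqn:us}
 u_s=1-(1-w_a)(1-w_b),\qquad w_a=u_au_s,\qquad w_b=u_bu_s.
\end{equation}
\end{lemma}

\begin{proof}
We compare solutions in an arbitrary commutative $\CC$-algebra. Given any tuple $(u_v)_{v\in V'}$, put $w_a=u_au_s$, $w_b=u_bu_s$, and $w_v=u_v$ for the other $v\in V$. Put $z_v=\prod_{y\in V}w_y^{\,c(v,y)}$. By Definition~\ref{def:move}, the $u$-equations of $c'$ are $u_v+z_v=1$ for $v\in V\setminus\{a,b\}$, together with
\[
 u_a+z_au_b=1,\qquad u_b+z_bu_a=1,\qquad u_s+z_az_b=1.
\]
Whatever $z_a$ and $z_b$ are, the first two of these equations imply
\begin{equation}\label{eqn:cramer}
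 u_a(1-z_az_b)=1-z_a,\qquad u_b(1-z_az_b)=1-z_b.
\end{equation}
So if $u$ solves the equations of $c'$, then $w_a=1-z_a$ and $w_b=1-z_b$. Hence $w$ solves the equations of $c$, and \eqref{eqn:two} and \eqref{eqn:us} hold.

Conversely, let $w$ solve the equations of $c$, so that $z_v=1-w_v$ for all $v$. Let $u_a,u_b$ satisfy \eqref{eqn:two}. Put $u_s=1-z_az_b$, and $u_v=w_v$ for the other $v$. By \eqref{eqn:cramer}, we have $u_au_s=w_a$ and $u_bu_s=w_b$. Thus $w$ is the tuple attached to $u$, and $u$ solves the equations of $c'$. The two constructions are mutually inverse.
\end{proof}

\begin{lemma}\label{lem:pieces}
The projection $U'\to U$ identifies the open subscheme $\{u_s\ne0\}$ with $\{(1-w_a)(1-w_b)\ne1\}$. The closed subscheme $\{u_s=0\}$ is the product of $U_{\{a,b\}}$ and the line $u_a+u_b=1$.
\end{lemma}

\begin{proof}
The linear system \eqref{eqn:two} has determinant $u_s$, which gives the first claim. By \eqref{eqn:us}, the ideals $(u_s)$ and $(w_a,w_b)$ of $R(c')$ coincide. Modulo this ideal, both equations in \eqref{eqn:two} become $u_a+u_b=1$.
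\end{proof}

The next lemma shows, in particular, that $u_s$ is not a zero divisor.

\begin{lemma}\label{lem:smooth}
The scheme $U'$ is smooth of dimension $n$ at each closed point $p'$. The coordinates $u_v$ that vanish at $p'$ have linearly independent differentials there.
\end{lemma}

\begin{proof}
Let $p\in U$ be the image of $p'$, and let $T=\{v\in V: w_v(p)=0\}$. Since $U$ and $U_T$ are smooth of dimensions $n$ and $n-|T|$, the differentials $dw_v$ with $v\in T$ are independent at $p$. If $u_s(p')\ne0$, then the lemma follows from Lemma~\ref{lem:pieces} and \eqref{eqn:us}.

Suppose that $u_s(p')=0$, so that $a,b\in T$. Then $u_a+u_b=1$ at $p'$, and by symmetry we may assume that $u_a(p')\ne0$. Where $u_a$ is invertible, put $\eta=u_b/u_a$. The difference of the two equations \eqref{eqn:two} is $w_bu_a-w_au_b=0$. So \eqref{eqn:two} is equivalent to
\[
 w_b=\eta w_a,\qquad u_a\big(1+(1-w_a)\eta\big)=1.
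\]
Thus $\{u_a\ne0\}$ is an open subscheme of the hypersurface $w_b=\eta w_a$ in $U\times\mathbb{A}^1$.

At $p'$, the equation of this hypersurface has differential $dw_b-\eta\,dw_a$. Hence $U'$ is smooth of dimension $n$ at $p'$, and the covectors $d\eta$ and $dw_v$, $v\in T\setminus\{b\}$, remain independent on it. The coordinates vanishing at $p'$ are $u_s=w_a/u_a$, the $u_v=w_v$ with $v\in T\setminus\{a,b\}$, and possibly $u_b=\eta u_a$. Their differentials are nonzero multiples of distinct covectors in this list.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometry}]
Let $S\in\Delta(c')$. By Lemma~\ref{lem:smooth}, the scheme $U'_S$ is smooth of pure dimension $n-|S|$, or empty. Put $\bar S=S$ if $s\notin S$, and $\bar S=(S\setminus\{s\})\cup\{a,b\}$ if $s\in S$. Then $\bar S\in\Delta(c)$, and $S$ does not contain both $a$ and $b$.

We first find a corner in $U'_S$. Choose a corner $w$ of $U_{\bar S}$. If $(w_a,w_b)\ne(0,0)$, then $s\notin S$, and $w$ lifts to the corner with $(u_a,u_b,u_s)=(w_a,w_b,1)$. This lift lies in $U'_S$. If $w_a=w_b=0$, then $w$ lifts to the two corners with $(u_a,u_b,u_s)=(0,1,0)$ and $(1,0,0)$. At least one of them lies in $U'_S$.

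Next we prove irreducibility. If $s\in S$, then by Lemma~\ref{lem:pieces} the scheme $U'_S$ is the product of $U_{\bar S}$ with a line or a point. If $s\notin S$, then by Lemma~\ref{lem:smooth} the function $u_s$ vanishes on no component of $U'_S$. So $U'_S\cap\{u_s\ne0\}$ is dense in $U'_S$. By Lemma~\ref{lem:pieces} and \eqref{eqn:us}, it is isomorphic to an open subset of the irreducible variety $U_S$.

The case $S=\emptyset$ also shows that $U'$ is birational to $U$. This completes the induction.
\end{proof}

\section{Matrix problems}\label{sec:matrix}

\subsection{Definitions}

The following notion is a version of the bimodule problems of \cite{CB90}.

\begin{definition}
A \emph{matrix problem} $\cP=(V,\Gamma,M,\partial)$ consists of
\begin{enumerate}
\item a finite set $V$ of \emph{vertices};
\item a basic finite-dimensional $k$-algebra $\Gamma$, with a complete set $(\varepsilon_v)_{v\in V}$ of primitive orthogonal idempotents;
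\item a finite-dimensional $\Gamma$-bimodule $M$;
\item a $k$-linear derivation $\partial:\Gamma\to M$ with $\partial\varepsilon_v=0$ for all $v$.
\end{enumerate}
\end{definition}

For finite-dimensional $V$-graded vector spaces $X$ and $Y$, put
\[
 \Gamma(X,Y)=\bigoplus_{v,w\in V}\varepsilon_w\Gamma\varepsilon_v\otimes\Hom_k(X_v,Y_w),
\]
and define $M(X,Y)$ in the same way. Elements of these spaces multiply as matrices, and $\partial$ acts entrywise. Reducing $f\in\Gamma(X,Y)$ modulo $\rad\Gamma$ gives linear maps $f_v:X_v\to Y_v$. The element $f$ is invertible exactly when all the $f_v$ are.

An object of the category $\Rep\cP$ is a pair $x=(X,m)$ with $m\in M(X,X)$. Its \emph{dimension vector} is $\bd(x)=(\dim X_v)_{v\in V}$. For objects $x=(X,m)$ and $y=(Y,m')$, define
\[
 \delta_{x,y}:\Gamma(X,Y)\to M(X,Y),\qquad \delta_{x,y}(f)=\partial f+m'f-fm.
\]
The morphisms from $x$ to $y$ are the elements of $\ker\delta_{x,y}$. We also put
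\[
 e_\cP(x,y)=\dim\coker\delta_{x,y}.
\]

A direct calculation gives the Leibniz rule
\begin{equation}\label{eqn:leibniz}
 \delta_{x,z}(gf)=g\,\delta_{x,y}(f)+\delta_{y,z}(g)\,f.
\end{equation}
Hence morphisms compose, and a morphism that is invertible as a matrix is an isomorphism. It also follows that $\bd$ and $e_\cP$ depend only on isomorphism classes. Direct sums are given by block diagonal matrices.

Let $k_v$ be the one-dimensional space concentrated in degree $v$. The endomorphism ring of an object $(k_v,m)$ is a subalgebra of $\varepsilon_v\Gamma\varepsilon_v$. It is therefore local, and the object is indecomposable.

\subsection{The matrix problem of an algebra}

Let $B=\End_\Lambda(P_1\oplus\dots\oplus P_n)$. Let $\Gamma=B\times B$, with the idempotents of the first factor labeled $i^+$ and those of the second labeled $i^-$. Let $M=\rad B$, on which the first factor acts from the left and the second from the right. Put $\cP_0=(V_0,\Gamma,M,0)$.

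Then $\Rep\cP_0$ is the category of minimal two-term complexes and chain maps. The entries $\bd(x)_{i^+}$ and $\bd(x)_{i^-}$ are the multiplicities of $P_i$ in degrees $0$ and $-1$.

\begin{lemma}\label{lem:initial}
For $x,y\in\Rep\cP_0$,
\[
 c_\Lambda(x,y)=c_0(\bd(x),\bd(y))+e_{\cP_0}(x,y)+e_{\cP_0}(y,x).
\]
\end{lemma}

\begin{proof}
Write $x=(P^{-1}\to P^0)$ and $y=(Q^{-1}\to Q^0)$. The space $\Hom(x,y[1])$ is the quotient of $\Hom_\Lambda(P^{-1},Q^0)$ by the image of $\delta_{x,y}$. This image lies in $\rad(P^{-1},Q^0)$, where it has codimension $e_{\cP_0}(x,y)$. The radical itself has codimension $\sum_i\bd(x)_{i^-}\bd(y)_{i^+}$. Now add the same count with $x$ and $y$ exchanged.
\end{proof}

\section{One step of the reduction}\label{sec:step}

Let $\cP=(V,\Gamma,M,\partial)$ be a matrix problem, and let $N\subseteq M$ be a sub-bimodule. We use a bar for reduction modulo $N$. Thus $\bar\cP=(V,\Gamma,M/N,\bar\partial)$, and an object $x$ of $\Rep\cP$ gives an object $\bar x$ of $\Rep\bar\cP$.

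\subsection{Passing to a sub-bimodule}

\begin{lemma}\label{lem:reduce}
Let $(x^v)_{v\in V'}$ be a finite family in $\Rep\cP$. Suppose that the $\bar x^v$ are pairwise non-isomorphic and have local endomorphism rings. Then there are a matrix problem $\cP'=(V',\Gamma',M',\partial')$ and a fully faithful additive functor $\Phi:\Rep\cP'\to\Rep\cP$ with the following properties.
\begin{enumerate}
\item If $x=\Phi(z)$, then $\bar x$ is the direct sum of the $\bar x^v$ with multiplicities $\bd(z)_v$. Conversely, if $\bar x$ is isomorphic to a direct sum of copies of the $\bar x^v$, then $x$ is isomorphic to some $\Phi(z)$.
\item If $x=\Phi(z)$ and $y=\Phi(z')$, then $e_\cP(x,y)=e_{\cP'}(z,z')+e_{\bar\cP}(\bar x,\bar y)$.
\item If $\Phi(Z,\mu)=(X,m)$, then $M'(Z,Z)=N(X,X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x^v=(X^v,m^v)$, and let $x^*=(X^*,m^*)$ be their direct sum. Let $\Gamma'=\End(\bar x^*)$. By hypothesis this algebra is basic, and the projections onto the summands are primitive idempotents. Let $M'=N(X^*,X^*)$, and let $\partial'$ be the restriction of $\delta_{x^*,x^*}$ to $\Gamma'$. It takes values in $M'$, it is a derivation by \eqref{eqn:leibniz}, and it kills the projections. This defines $\cP'$.

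For a $V'$-graded space $Z$, put $X(Z)=\bigoplus_vX^v\otimes Z_v$ and $m(Z)=\bigoplus_vm^v\otimes1$. Then $M'(Z,Z')=N(X(Z),X(Z'))$. Also, $\Gamma'(Z,Z')$ is the space of morphisms in $\Rep\bar\cP$ from $(X(Z),\bar m(Z))$ to $(X(Z'),\bar m(Z'))$. Define
\[
 \Phi(Z,\mu)=\big(X(Z),\,m(Z)+\mu\big).
\]
Property (3) and the first half of (1) are immediate.

Let $x=\Phi(z)$ and $y=\Phi(z')$. The kernel of $\delta_{\bar x,\bar y}$ is $\Gamma'(Z,Z')$, and the restriction of $\delta_{x,y}$ to this kernel is $\delta_{z,z'}$. Hence $\ker\delta_{x,y}=\ker\delta_{z,z'}$, so $\Phi$ is a fully faithful functor. We also obtain an exact sequence
\[
 0\to\coker\delta_{z,z'}\to\coker\delta_{x,y}\to\coker\delta_{\bar x,\bar y}\to0,
\]
which proves (2).

Finally, let $x=(X,m)$, and let $f$ be an isomorphism from $\bar x$ to $(X(Z),\bar m(Z))$. Put $m'=(fm-\partial f)f^{-1}$. Then $f$ is an isomorphism from $x$ to $(X(Z),m')$ in $\Rep\cP$, and $\bar m'=\bar m(Z)$. So $x\cong\Phi(Z,m'-m(Z))$.
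\end{proof}

\subsection{The three cases}

Now suppose that $M\ne0$ and that $N$ is a maximal sub-bimodule. Since $\Gamma$ is basic and $k$ is algebraically closed, $M/N$ is one-dimensional and is killed by $\rad\Gamma$ on both sides. It equals $\varepsilon_b(M/N)\varepsilon_a$ for unique $a,b\in V$. After choosing a basis, an object of $\Rep\bar\cP$ is a graded space $X$ with a linear map $\bar m:X_a\to X_b$, and
\begin{equation}\label{eqn:deltabar}
 \delta_{\bar x,\bar y}(f)=\bar\partial f+\bar m'f_a-f_b\bar m\ \in\ \Hom_k(X_a,Y_b).
\end{equation}

\begin{lemma}\label{lem:cases}
One of the following cases occurs.
\begin{enumerate}
\item[(R)] $\bar\partial\ne0$. Then $e_{\bar\cP}=0$, and every object of $\Rep\bar\cP$ is isomorphic to a direct sum of copies of the $(k_v,0)$.
\item[(E)] $\bar\partial=0$ and $a\ne b$. Then every object of $\Rep\bar\cP$ is isomorphic to a direct sum of copies of the $(k_v,0)$ and of $\sigma=(k_a\oplus k_b,\mathrm{id})$. The ring $\End(\sigma)$ is local, and
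\[
 e_{\bar\cP}(\bar x,\bar y)=\dim\ker\bar m\cdot\dim\coker\bar m'.
\]
\item[(L)] $\bar\partial=0$ and $a=b$. Then $\Rep\cP$ has infinitely many isomorphism classes of objects of dimension vector $a$. Each such object $x$ satisfies $e_\cP(x,x)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(R) The map $\bar\partial$ kills the idempotents and is supported on $\varepsilon_b\Gamma\varepsilon_a$. So there is $\rho\in\varepsilon_b(\rad\Gamma)\varepsilon_a$ with $\bar\partial\rho=1$. By \eqref{eqn:deltabar}, we have $\delta_{\bar x,\bar y}(\rho\otimes h)=h$ for every $h:X_a\to Y_b$. Hence $e_{\bar\cP}=0$. Moreover, $1+\rho\otimes\bar m$ is an isomorphism from $(X,\bar m)$ to $(X,0)$.

(E) The decomposition is the normal form of a linear map. An endomorphism $f$ of $\sigma$ satisfies $f_a=f_b$, so it is a scalar plus a nilpotent element. The image of \eqref{eqn:deltabar} consists of the maps $X_a\to Y_b$ that send $\ker\bar m$ into the image of $\bar m'$. So the cokernel is $\Hom_k(\ker\bar m,\coker\bar m')$.

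(L) For $x=(k_a,m)$, the element $\bar m$ is a scalar, and every scalar occurs. By \eqref{eqn:deltabar} this scalar is an isomorphism invariant, and $\delta_{\bar x,\bar x}=0$. Thus $\coker\delta_{x,x}$ surjects onto $M/N$.
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

We now carry an exponent matrix along with the reduction.

\begin{definition}\label{def:stage}
A \emph{stage} consists of a matrix problem $\cP$ with vertex set $V$, an exponent matrix $c$ on $V$, and a fully faithful additive functor $\Rep\cP\to\Rep\cP_0$. Regarding objects of $\Rep\cP$ as complexes through this functor, we require that
\begin{equation}\label{eqn:stage}
 c_\Lambda(x,y)=c(\bd(x),\bd(y))+e_\cP(x,y)+e_\cP(y,x)
\end{equation}
for all $x,y\in\Rep\cP$.
\end{definition}

By Lemma~\ref{lem:initial}, the pair $(\cP_0,c_0)$ is a stage.

\begin{lemma}\label{lem:next}
Let $(\cP,c)$ be a stage, and let $N$ be a maximal sub-bimodule of $M$ of type \textup{(R)} or \textup{(E)}. Then there is a stage $(\cP',c')$ for which $\Phi:\Rep\cP'\to\Rep\cP$ is an equivalence. In case \textup{(R)} we have $c'=c$. In case \textup{(E)}, the matrix $c'$ is obtained from $c$ by the pentagon move at $\{a,b\}$.
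\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:reduce} to the objects $x^v=(k_v,0)$ for $v\in V$. In case (E), include also a lift $x^s$ of $\sigma$. By Lemma~\ref{lem:cases} and Lemma~\ref{lem:reduce}(1), the functor $\Phi$ is an equivalence.

Let $x=\Phi(z)$ and $y=\Phi(z')$. In case (R), we have $\bd(x)=\bd(z)$ and $e_\cP(x,y)=e_{\cP'}(z,z')$. In case (E), we have $\bd(x)=\pi\bd(z)$. The kernel of $\bar m$ has dimension $\bd(z)_a$, and the cokernel of $\bar m'$ has dimension $\bd(z')_b$. So Lemma~\ref{lem:reduce}(2) gives
\[
 e_\cP(x,y)=e_{\cP'}(z,z')+\bd(z)_a\,\bd(z')_b.
\]
Substituting into \eqref{eqn:stage} gives the same identity for $(\cP',c')$.
\end{proof}

\begin{theorem}\label{thm:repfinite}
If $\Lambda$ is representation-finite, then $c_\Lambda$ is pentagonal of rank $n$.
\end{theorem}

\begin{proof}
Start from $(\cP_0,c_0)$. As long as $M\ne0$, choose a maximal sub-bimodule and apply Lemma~\ref{lem:next}. At every stage, $\Rep\cP$ is equivalent to $\Rep\cP_0$, so it has finitely many indecomposables. Case (L) therefore never occurs.

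To see that the process stops, let $(X,m)$ be the direct sum of all indecomposables, one from each isomorphism class. Up to isomorphism, these objects correspond to one another under the equivalences. Each $(k_v,0)$ is among the summands, so $X_v\ne0$ for every vertex $v$. Hence $N(X,X)$ is a proper subspace of $M(X,X)$. By Lemma~\ref{lem:reduce}(3), the integer $\dim M(X,X)$ drops at every step.

We thus reach a stage $(\cP,c)$ with $M=0$, where $c$ is pentagonal of rank $n$. The indecomposables of $\Rep\cP$ are now exactly the $(k_v,0)$, so $V$ is in bijection with $\ind\cK$. Since $e_\cP=0$, equation \eqref{eqn:stage} says that $c_\Lambda=c$.
\end{proof}

\begin{corollary}
Let $\Lambda$ be representation-finite. Then $U(c_\Lambda)$ is the only $n$-dimensional closed subvariety of $\CC^{\ind\cK}$ on which \eqref{eqn:uLambda} holds, and the $u$-equations generate its ideal. In particular, it coincides with the variety of \cite{AFPST25}.
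\end{corollary}

\begin{proof}
By Theorems~\ref{thm:geometry} and~\ref{thm:repfinite}, the scheme $U(c_\Lambda)$ is integral of dimension $n$.
\end{proof}

\begin{remark}
By Lemma~\ref{lem:presentation}, a move gives a bijection between the points whose coordinates all lie in $(0,1)$. For such points, \eqref{eqn:cramer} and the five-term relation for the Rogers dilogarithm $L$ give
\[
 L(1-w_a)+L(1-w_b)=L(1-u_a)+L(1-u_b)+L(1-u_s).
\]
Since $L(u)+L(1-u)=\pi^2/6$, we get $\sum_xL(1-u_x)=n\pi^2/6$ on the positive part of $U(c_\Lambda)$. Dilogarithm identities of this kind were established in \cite{AFPST25}. The proof above derives this one from $|\ind\cK|-2n$ five-term relations.
\end{remark}

\section{$\tau$-tilting finite algebras}\label{sec:C}

A $\tau$-tilting finite algebra may have infinitely many indecomposable modules, and the reduction of Section~\ref{sec:B} may then run into case (L). We avoid this by skipping the moves at incompatible pairs.

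\begin{theorem}\label{thm:fan}
Let $\Lambda$ be $\tau$-tilting finite. Then its $g$-fan is obtained from the fan of coordinate orthants by finitely many star subdivisions of two-dimensional cones. Each of these adds the ray through the sum of the two primitive generators.
\end{theorem}

\begin{proof}
We construct a sequence of stages $(\cP,c)$. Each comes with a linear map $g:\ZZ^V\to\ZZ^n$ such that $g(\bd(x))$ is the $g$-vector of $x$, and has the following properties.
\begin{enumerate}
\item[(i)] Every presilting complex is isomorphic to an object of $\Rep\cP$.
\item[(ii)] The diagonal of $c$ is zero.
\item[(iii)] The map $g$ is a bijection from the set of vectors in $\ZZ_{\ge0}^V$ whose support lies in $\Delta(c)$ onto $\ZZ^n$.
\end{enumerate}
The stage $(\cP_0,c_0)$ has these properties, with $g(i^\pm)=\pm[P_i]$.

Consider such a stage. All terms of \eqref{eqn:stage} are nonnegative. So for a presilting $x$, the support of $\bd(x)$ lies in $\Delta(c)$, and $e_\cP(x,x)=0$. Now let $v\in V$. By Theorem~\ref{thm:complete} and (i), there is a presilting $p_v\in\Rep\cP$ with $g$-vector $g(v)$. By (ii) and (iii),
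\begin{equation}\label{eqn:pv}
 \bd(p_v)=v.
\end{equation}
In particular, $p_v$ is indecomposable.

Suppose that $M\ne0$, and choose a maximal sub-bimodule $N$. Case (L) is impossible, because $e_\cP(p_a,p_a)=0$. In case (R), we apply Lemma~\ref{lem:next}, and $c$ and $g$ do not change. Case (E) splits in two.

\emph{Case (E) with $c(a,b)=0$.} We apply Lemma~\ref{lem:next} and put $g'=g\circ\pi$. Property (i) is preserved because $\Phi$ is an equivalence. By Lemma~\ref{lem:complex}, property (ii) is preserved, and $\Delta(c')$ is the subdivision of $\Delta(c)$ at $\{a,b\}$. A nonnegative vector $\xi$ supported on a face of $\Delta(c)$ has a unique nonnegative preimage under $\pi$ supported on a face of $\Delta(c')$, namely the one with $s$-coordinate $\min(\xi_a,\xi_b)$. This gives (iii). The cones spanned by the images of the faces undergo the star subdivision at $g(a)+g(b)$.

\emph{Case (E) with $c(a,b)>0$.} We apply Lemma~\ref{lem:reduce} to the objects $(k_v,0)$ only, so that $V'=V$. Let $c'$ be obtained from $c$ by adding $1$ to $c(a,b)$ and $c(b,a)$, and keep $g$. Objects in the image of $\Phi$ have $\bar m=0$. So Lemma~\ref{lem:reduce}(2) and Lemma~\ref{lem:cases} show that $(\cP',c')$ satisfies \eqref{eqn:stage}. Since $\Delta(c')=\Delta(c)$, properties (ii) and (iii) persist. A presilting object $(X,m)$ has $X_a=0$ or $X_b=0$, because $\{a,b\}\notin\Delta(c)$. Hence $\bar m=0$, and (i) follows from Lemma~\ref{lem:reduce}(1).

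Let $(X,m)$ be the direct sum of the finitely many indecomposable presilting objects. By \eqref{eqn:pv}, we have $X_v\ne0$ for all $v$ at each stage. So $\dim M(X,X)$ drops at every step, and we reach a stage with $M=0$. There the indecomposables are the $(k_v,0)$, and $c_\Lambda=c$ on them. By (i) and (ii), they are exactly the indecomposable presilting objects. Therefore $\Delta(c)=\Delta(\Lambda)$, and the fan we have constructed is the $g$-fan.
\end{proof}

In toric terms, the variety of the $g$-fan is obtained from $(\mathbb{P}^1)^n$ by successively blowing up invariant subvarieties of codimension two.

Recall that the $h$-polynomial of a simplicial $(n-1)$-sphere can be written uniquely as $\sum_i\gamma_it^i(1+t)^{n-2i}$. For flag spheres, Gal \cite{Gal05} conjectured that all $\gamma_i$ are nonnegative. Nevo and Petersen \cite{NP11} conjectured that $(\gamma_i)$ is the $f$-vector of a flag complex. Aisbett and Volodin \cite{AV20} proved the latter statement for every sphere obtained from the boundary of a cross-polytope by edge subdivisions.

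\begin{corollary}\label{cor:gamma}
Let $\Lambda$ be $\tau$-tilting finite.
\begin{enumerate}
\item There is a pentagonal matrix $\tilde c$ of rank $n$, with zero diagonal, such that $\Delta(\tilde c)=\Delta(\Lambda)$. Thus $U(\tilde c)$ is a smooth binary geometry for $\Delta(\Lambda)$.
\item The $\gamma$-vector of $\Delta(\Lambda)$ is the $f$-vector of a flag complex. In particular, it is nonnegative.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:fan}, the complex $\Delta(\Lambda)$ is obtained from $\Delta(c_0)$ by edge subdivisions. Part (2) then follows from \cite{AV20}. For (1), apply the pentagon moves at the same edges to $c_0$, and use Lemma~\ref{lem:complex} and Theorem~\ref{thm:geometry}.
\end{proof}

\end{document}
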